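\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Tks}{\operatorname{Tks}}
\newcommand{\Fl}{\operatorname{Flux}}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Tmin}{T_{\min}}

\title[A universal systolic inequality]{Crossing number, cylindrical capacity and a universal systolic inequality on the tight three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The contact volume bounds neither the minimal period of a Reeb flow nor the symplectic capacities of a star-shaped domain. On the three-sphere this volume counts the crossings of the flow lines with signs. We show that both bounds hold once the signs are dropped. For every star-shaped domain in $\R^4$, the square of the cylindrical capacity is at most a universal constant times the asymptotic crossing number of the Reeb flow on the boundary. In particular, all tight contact forms on the three-sphere satisfy a systolic inequality, with no convexity or index assumption. The main step is a sharp embedding theorem: the cylindrical capacity is at most half the trunkenness of the Reeb flow, with equality for dynamically convex domains. The embedding is built from a quantitative version of Giroux's theory of families of convex spheres.
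\end{abstract}
\maketitle

\section{Introduction and the results}

This paper is about Reeb flows on the tight three-sphere and the domains that they bound. We equip $\R^4=\C^2$ with the forms
$$\lambda_0=\tfrac12\sum_j(x_j\,dy_j-y_j\,dx_j),\qquad \omega_0=d\lambda_0,$$
and use the same symbols for the corresponding forms on $\C$. A \textit{star-shaped domain} is a compact neighbourhood $X$ of the origin whose boundary is smooth and transverse to the radial direction. We identify $\partial X$ with $S^3$ by radial projection. Then $\alpha:=\lambda_0|_{\partial X}$ is a contact form for the standard tight contact structure $\xi$, and every positive contact form for $\xi$ arises in this way. We write $\Tmin(\alpha)$ for the least period of a closed Reeb orbit and $\vol(\alpha)=\int\alpha\wedge d\alpha$ for the contact volume. The \textit{cylindrical capacity} $c_Z(X)$ is the infimum of all $a$ such that $X$ embeds symplectically into $Z(a):=\R^2\times D(a)$, where $D(a)\subset\C$ is the round disc of area $a$. It is the largest normalized symplectic capacity. The first Ekeland--Hofer capacity \cite{EkH} is the period of a closed orbit, and therefore
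\begin{equation}\label{TcZ}
\Tmin(\alpha)\leq c_Z(X).
\end{equation}

One can measure the size of a flow by the amount of it that has to cross a moving surface. The \textit{flux} through a surface $S\subset S^3$, counted without signs, is
$$\Fl(S):=\int_S|d\alpha|.$$
A \textit{height function} is a Morse function $h:S^3\to\R$ with exactly two critical points. Following Dehornoy and Rechtman \cite{DR}, we define the \textit{trunkenness} of the Reeb flow by
$$\Tks(\alpha):=\inf_h\,\sup_t\,\Fl\big(h^{-1}(t)\big),$$
where $h$ runs over all height functions. This invariant is modelled on the trunk of a knot and depends only on the $2$-form $d\alpha$ up to diffeomorphism. Our first result is that it controls symplectic embeddings.

\begin{thm}\label{maintrunk}
Every star-shaped domain $X\subset\R^4$ satisfies
$$c_Z(X)\leq\tfrac12\Tks(\alpha).$$
If $\alpha$ is dynamically convex, then equality holds.
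\end{thm}

Here $\alpha$ is \textit{dynamically convex} if all closed Reeb orbits have Conley--Zehnder index at least three. This is the case when $\partial X$ is strictly convex.

The main application is a systolic inequality, and we first recall its background. Croke \cite{Croke} bounded the length of the shortest closed geodesic on a Riemannian two-sphere by a constant times the square root of the area. Inequalities of this type for Finsler metrics are studied in \cite{APBT}. For convex domains, Artstein-Avidan, Milman and Ostrover \cite{AMO} bounded all normalized capacities in terms of the volume, although the sharp constant conjectured by Viterbo is incorrect \cite{HKO}. In dimension three, these results bound the \textit{systolic ratio}
$$\rho(\alpha):=\frac{\Tmin(\alpha)^2}{\vol(\alpha)}$$
under some convexity assumption.

Without such an assumption there is no bound. Hermann \cite{Hermann} found star-shaped domains with $c_Z\geq1$ and arbitrarily small volume. Abbondandolo, Bramham, Hryniewicz and Salom\~ao showed that $\rho$ is unbounded on $(S^3,\xi)$ \cite{ABHS1}, and later on every closed contact three-manifold \cite{ABHS3}. Sa\u{g}lam \cite{Saglam} extended this to all dimensions, and Bott-integrability does not restore the bound \cite{GHS}. One is thus led to ask which invariant of the flow should take the place of the volume.

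A candidate comes from hydrodynamics. Compose an orientation preserving diffeomorphism of $S^3$ with the stereographic projection, and let $B$ be the vector field on $\R^3$ that corresponds to the $2$-form $d\alpha$ under the Euclidean volume form. The contact volume is the helicity of $B$. So it is given by the Gauss integral
\begin{equation}\label{gauss}
\vol(\alpha)=\frac1{4\pi}\iint_{\R^3\times\R^3}\frac{\langle B(p)\times B(q),\,p-q\rangle}{|p-q|^3}\,dp\,dq,
\end{equation}
see \cite[Chapter III]{AK}. This integral counts the crossings of the flow lines with signs, averaged over all directions of projection. Following Freedman and He \cite{FH}, we define the \textit{asymptotic crossing number} by dropping the signs:
\begin{equation}\label{crdef}
\crn(\alpha):=\inf\,\frac1{4\pi}\iint_{\R^3\times\R^3}\frac{|\langle B(p)\times B(q),\,p-q\rangle|}{|p-q|^3}\,dp\,dq.
\end{equation}
The infimum is taken over all choices of the diffeomorphism. Like the volume, $\crn$ is invariant under diffeomorphisms and is homogeneous of degree two in $\alpha$.

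\begin{thm}\label{mainsys}
Every star-shaped domain $X\subset\R^4$ satisfies
$$\Tmin(\alpha)^2\leq c_Z(X)^2\leq1352\,\crn(\alpha).$$
\end{thm}

So on the tight three-sphere, cancellation between positive and negative crossings is the only way in which the systolic inequality, or Viterbo's inequality up to a constant, can fail. For a given choice of coordinates, let $c_+$ and $c_-$ be the positive and the negative part of the integral \eqref{gauss}. Then $\vol(\alpha)=c_+-c_-$ and $\crn(\alpha)\leq c_++c_-$, which gives the following.

\begin{cor}
If $c_-\leq\vartheta\,c_+$ for some choice of coordinates and some $\vartheta\in[0,1)$, then
$$\rho(\alpha)\leq\frac{c_Z(X)^2}{\vol(\alpha)}\leq1352\,\frac{1+\vartheta}{1-\vartheta}.$$
\end{cor}

In particular, in the examples of \cite{Hermann} and \cite{ABHS1} almost half of all crossings are negative, whatever the coordinates.

The key step towards both theorems is the following embedding statement.

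\begin{prop}\label{keyprop}
Let $h$ be a height function all of whose levels have flux less than $2a$. Then $c_Z(X)\leq a$.
\end{prop}

We combine it with two upper bounds on the trunkenness.

\begin{prop}\label{bounds}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\alpha$ we have $\Tks(\alpha)\leq52\sqrt{2\crn(\alpha)}$.
\item If a closed Reeb orbit of period $T$ binds an open book whose pages are disc-like global surfaces of section, then $\Tks(\alpha)\leq2T$.
\end{enumerate}
\end{prop}

Let us deduce the theorems. The inequality in Theorem \ref{maintrunk} is a restatement of Proposition \ref{keyprop}. Together with \eqref{TcZ} and Proposition \ref{bounds}(i) it gives Theorem \ref{mainsys}. Now let $\alpha$ be dynamically convex. By Edtmair \cite{Edt}, $c_Z(X)$ is the infimum of the periods of the unknotted closed orbits of self-linking number $-1$. Each of these orbits binds an open book as in (ii), see \cite{Hry} and \cite[Theorem 1.3]{HS}. Hence $\Tks(\alpha)\leq2c_Z(X)$, which is the equality statement.

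The closest earlier result is Edtmair's theorem \cite[Theorem 1.3]{Edt} that a $\partial$-strong disc-like global surface of section of area $a$ yields an embedding into $Z(a)$. A general star-shaped domain has no such section, whereas Proposition \ref{keyprop} asks for no transversality and applies to all of them. The use of the unsigned flux through a single sphere to bound periods goes back to Hofer \cite{Hofer} and to Eliashberg and Hofer \cite{ElH}, who fill the sphere with holomorphic discs. Dehornoy and Rechtman \cite{DR} related height functions that realize the trunkenness to unknotted periodic orbits.

The proof of Proposition \ref{keyprop} uses no holomorphic curves. Its first half follows Giroux's proof of the uniqueness of the tight contact structure on $S^3$ \cite{Gir00}, in which all levels of a height function are made convex. Our addition there is the control of the flux. In the second half, the cones over the levels become the slices of the cylinder, and we show that the reduction of $X$ along each cone has area at most half the flux. Proposition \ref{bounds}(i) rests on the diastolic inequality of Balacheff and Sabourau \cite{BS}, in the form given by Liokumovich \cite{Lio}.

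We have made no effort to optimize the constant in Theorem \ref{mainsys}, and we do not treat overtwisted contact forms. We also do not decide whether $\rho$ is bounded on dynamically convex forms, see \cite{ABHS2}. By Theorem \ref{maintrunk}, a positive answer would follow from an inequality $\Tks^2\leq C\vol$ for these flows.

\section{Convex spheres}\label{secconvex}

In this section we collect what we need from Giroux's theory of surfaces in contact three-manifolds. Proofs can be found in \cite{Gir91,Gir00} and in the notes \cite{Massot}.

Let $S\subset S^3$ be a co-oriented embedded sphere. Levels of a height function are co-oriented towards increasing values. Put $\beta:=\alpha|_S$ and choose a positive area form $\Omega$ on $S$. The \textit{characteristic foliation} is directed by the vector field $V$ with $\imath_V\Omega=\beta$. At a zero of $V$ the divergence does not vanish, and its sign is the \textit{sign} of the zero. Sources are positive, sinks are negative, and saddles can have either sign. A leaf that runs from a negative zero to a positive zero is \textit{retrograde}. Since $\xi$ is tight, there are no closed leaves. We say that $S$ is \textit{Morse--Smale} if all zeros are nondegenerate and no leaf joins two saddles. We say that $S$ is \textit{critical} if all zeros are nondegenerate, there is exactly one saddle connection, and this connection is retrograde.

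The sphere $S$ is \textit{convex} if some contact vector field $Z$ is positively transverse to it. With $u:=\alpha(Z)$, the transversality reads
\begin{equation}\label{convex}
u\,d\beta+\beta\wedge du>0\quad\text{on }S.
\end{equation}
This condition is open and convex in $u$, and it involves only $u|_S$. We use the following facts.
\begin{enumerate}[label=(cs\arabic*)]
\item\label{cs1} If $V$ has finitely many zeros, then $S$ is convex if and only if there is no retrograde leaf.
\item\label{cs2} If $S$ is Morse--Smale, then the sources and the stable manifolds of the positive saddles form a tree. Indeed, this graph is a deformation retract of $\{u>0\}$, which is a disc by Giroux's tightness criterion \cite[Theorem 3.5]{Honda}.
\item\label{cs3} Let $\mathcal T\subset S$ be a compact tree made of nondegenerate sources and of stable manifolds of nondegenerate positive saddles. Then $\mathcal T$ has arbitrarily small disc neighbourhoods $N$ such that $V$ points outwards along $\partial N$ and some positive multiple $\mu$ of $\beta$ satisfies $d\mu>0$ on $N$. This is the construction by which Morse--Smale surfaces are shown to be convex.
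\item\label{cs4} Let $I$ be a compact interval of regular values of a height function, with convex levels at its end points. After a $C^\infty$-small perturbation supported over the interior of $I$, every level over $I$ is convex or critical. This follows from \ref{cs1} by making the family of characteristic foliations generic, which is possible by Gray's theorem.
\end{enumerate}

We need Giroux's crossing lemma \cite{Gir00} in a first order form, so we include the computation.

\begin{lem}\label{crossing}
Let $S$ be a critical sphere with tubular neighbourhood $S\times(-1,1)$, and let $v_0,v_1$ be positive functions on $S$. Consider functions
$$G=\tau\big((1-\kappa)v_0+\kappa v_1\big)+O(\tau^2)\quad\text{in }C^\infty(S),$$
where $\kappa\in[0,1]$ is a constant. Then the graph of $G$ is Morse--Smale for all small $\tau\neq0$, uniformly in $\kappa$.
\end{lem}

\begin{proof}
Let $\gamma:\R\to S$ be the retrograde trajectory of $V$, and put
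$$E(s):=\exp\Big(-\int_0^s\operatorname{div}V(\gamma(s'))\,ds'\Big).$$
Since $\gamma$ runs from a negative to a positive saddle, $E$ decays exponentially at both ends. Let $z$ be the normal coordinate and put $u_0:=\alpha(\partial_z)$ and $\eta:=(\imath_{\partial_z}d\alpha)|_S$. The normal variation $v\,\partial_z$ changes $\beta$ to first order by $d(vu_0)+v\eta$. Up to a nonzero constant, the rate at which the two separatrices split is the Melnikov integral
$$\int_\R E\,\big(V(vu_0)+v\,\eta(V)\big)\,ds=\int_\R E\,v\,\big(u_0\operatorname{div}V+\eta(V)\big)\,ds.$$
We have
$$\big(u_0\operatorname{div}V+\eta(V)\big)\,\Omega=\imath_{\partial_z}(\alpha\wedge d\alpha)|_S>0,$$
so the integral is positive whenever $v>0$. Hence the connection is broken for small $\tau\neq0$. Every other separatrix of $S$ joins a saddle to a source or a sink, and this persists. The two broken separatrices follow such separatrices, so no new connection appears.
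\end{proof}

\begin{lem}\label{flatten}
Let $S=h^{-1}(t_0)$ be a critical sphere. Let $\hat\alpha$ be a positive multiple of $\alpha$ such that $\hat\beta:=\hat\alpha|_S$ satisfies $d\hat\beta>0$ on a closed disc $\Delta\subset S$. Then $h$ can be changed over an arbitrarily short interval around $t_0$ so that the following hold.
\begin{itemize}
\item The sphere $S$ is still the level $t_0$. The other levels over this interval are Morse--Smale and $C^\infty$-close to $S$.
\item For some $\tau_0>0$ there is an embedded box $\Delta\times[-\tau_0,\tau_0]$, with second coordinate $z$, on which $h=t_0+z$ and $\hat\alpha=dz+\hat\beta$.
\end{itemize}
\end{lem}

\begin{proof}
The Reeb vector field of $\hat\alpha$ is positively transverse to $\Delta$. Choose a vector field that agrees with it near $\Delta$ and is positively transverse to $S$. In a tubular neighbourhood, let $G^1_\tau$ be the function whose graph is the image of $S$ under the time $\tau$ flow of this vector field. Let $G^0_\tau$ be the function whose graph is $h^{-1}(t_0+\tau)$. The new levels are the graphs of
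$$G_\tau:=(1-\kappa(\tau))\,G^0_\tau+\kappa(\tau)\,G^1_\tau .$$
Here $\kappa$ is a logarithmic cut-off: it equals $1$ near $0$, it has small support, and $|\tau\kappa'(\tau)|$ is small. Since $G^1_\tau-G^0_\tau=O(\tau)$, we get $\partial_\tau G_\tau>0$, so the graphs form a foliation. Lemma \ref{crossing} gives the first property. The box is swept out by the Reeb flow of $\hat\alpha$.
\end{proof}

\section{Proof of the key proposition}

Let $h$ be as in Proposition \ref{keyprop}. It is convenient to work with a relaxed version of the flux, namely
$$\Fl^*(S):=\inf\Big\{\int_S|d(k\alpha)|\;\Big|\;k\in C^\infty(S^3),\ k\geq1\Big\}\leq\Fl(S).$$
The condition $\Fl^*(S)<2a$ is open in the $C^1$ topology. By a Darboux chart we mean coordinates $(\zeta,w)\in\R\times\C$ in which $\alpha$ equals
$$\alpha_{\rm st}:=d\zeta+\lambda_0(w).$$

\textbf{A height function with convex levels.}
We begin by improving $h$.

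\begin{lem}\label{convexlevels}
There is a height function $h$ with the following properties.
\begin{enumerate}[label=\textup{(h\arabic*)}]
\item\label{h1} In Darboux charts centred at the two critical points, $h={\rm const}\pm(\zeta^2+|w|^2)$.
\item\label{h2} Every regular level is convex.
\item\label{h3} Every regular level $S$ satisfies $\Fl^*(S)<2a$.
\end{enumerate}
\end{lem}

\begin{proof}
In a ball of small radius $r$ around each critical point, interpolate between $h$ and the function in \ref{h1} by a logarithmic cut-off in the radius. The new levels are radial graphs of bounded slope, so their flux is $O(r^2)$. The levels close to the critical points are convex, because they are transverse to the contact vector field
\begin{equation}\label{dilation}
Z_{\rm st}:=\zeta\,\partial_\zeta+\tfrac12\,w\,\partial_w .
\end{equation}
By \ref{cs4} we may assume that every non-convex level is critical. These levels form a compact set, and they are isolated by Lemma \ref{crossing}. So there are finitely many of them. We remove each one by a change over a short interval of levels.

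Let $S=h^{-1}(t_0)$ be critical, and let $p$ be the positive saddle at which the retrograde leaf ends. By the Poincar\'e--Bendixson theorem, every other stable separatrix on $S$ comes from a source. Let $\Gamma$ be the graph formed by the sources and by the stable manifolds of the positive saddles other than $p$. It persists on nearby levels, so it has no cycles by \ref{cs2}. Let $\mathcal T$ be the component of $\Gamma$ from which the second stable separatrix of $p$ issues.

We make two modifications of the same type. In a box given by Lemma \ref{flatten}, we replace the disc $\Delta\times\{\tau\}$ by the graph
\begin{equation}\label{graph}
z=\tau+\kappa(\tau)\,g .
\end{equation}
Here $g$ is supported in the interior of $\Delta$, and $\kappa:\R\to[0,1]$ equals $1$ for $|\tau|\leq\tau_0/3$ and $0$ for $|\tau|\geq2\tau_0/3$. If $g$ is $C^0$-small, these graphs foliate the box and we obtain a new height function. The characteristic foliation of the graph \eqref{graph} is defined by $\hat\beta+\kappa(\tau)\,dg$.

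\smallskip
\textit{Step 1: replacing $\mathcal T$ by a single source.}
Let $N$ and $\mu$ be given by \ref{cs3}, with $N$ disjoint from $\Gamma\setminus\mathcal T$ and from all zeros outside $\mathcal T$. Apply Lemma \ref{flatten} with $\Delta=N$ and $\hat\beta=\mu$. Let $(\widehat N,\mu)$ be the completion of the Liouville domain $(N,\mu)$. Denote its Liouville vector field by $Y$ and the flow of $Y$ by $Y^s$.

The end of $\widehat N$ is the positive half of the symplectization of a circle, so it can be identified with the end of $(\C,\lambda_0)$. By Stokes' theorem the two remaining discs have equal areas. Hence there is a symplectomorphism $j:\C\to\widehat N$ with $j^*\mu=\lambda_0$ outside a compact set. It follows that $j^*(\mu+dg_0)=\lambda_0$ for some compactly supported function $g_0$. Choose a compactly supported function $\chi_0:\widehat N\to[0,1]$ that equals $1$ near $N\cup{\rm supp}(g_0)$. For large $s$ put
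$$g:=e^{-s}\,g_0\circ Y^s,\qquad\chi:=\chi_0\circ Y^s .$$
Both functions are supported in the interior of $N$. The sup norm of $g$ and the $d\mu$-area of ${\rm supp}(\chi)$ are $O(e^{-s})$, and $Y\chi$ is bounded independently of $s$. Moreover
$$\mu+dg=e^{-s}(Y^s)^*(\mu+dg_0)$$
is diffeomorphic to $\lambda_0$. So its foliation has a single zero $e$, and near $e$ the leaves are the rays of a smooth chart.

We perform \eqref{graph} and put $g_\tau:=\kappa(\tau)g$. For $\tau_0/3<|\tau|<2\tau_0/3$ we perturb the family $g_\tau$ generically inside the set $\{\chi=1\}$, so that each form $\mu+dg_\tau$ has finitely many zeros.

Let us check \ref{h3}. On the box we have $\alpha=F(dz+\mu)$ with $F>0$. Put $M:=\max F$ and
$$F'_\tau:=(1-\chi)\,F(\cdot,\tau)+\chi M .$$
On the new level, the form $F'_\tau\,(\mu+dg_\tau)$ is the restriction of $k\alpha$ for a function $k\geq1$ that equals $1$ outside ${\rm supp}(\chi)$. Its differential is $M\,d\mu$ near ${\rm supp}(g_\tau)$ and $(F'_\tau+YF'_\tau)\,d\mu$ elsewhere in $N$. So ${\rm supp}(\chi)$ contributes $O(e^{-s})$ to $\int|d(k\alpha)|$, and \ref{h3} holds for large $s$.

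No leaf enters $N$, and all zeros in $N$ are positive. Hence the leaves that issue from negative zeros are unchanged. By \ref{cs1} the new levels with $\tau\neq0$ are convex. The new level $t_0$, which we call $S$ again, is critical. Its positive zeros are $e$, $p$ and those in $\Gamma\setminus\mathcal T$.

\smallskip
\textit{Step 2: cancelling $e$ and $p$.}
This is the Giroux--Fuchs elimination, carried out in a thin strip. Extend the separatrix from $e$ to $p$ slightly, along the opposite ray at $e$ and along the retrograde leaf at $p$. This gives a smooth arc $L$ tangent to $V$. Choose oriented coordinates $(x,y)$ near $L$ with $L\subset\{y=0\}$, $e=(-1,0)$ and $p=(1,0)$. After multiplying $V$ by a positive function we have
$$V=A\,\partial_x+yB\,\partial_y,\qquad A(x,0)=1-x^2 .$$
At $e$ and $p$, both $B$ and $\partial_xA+B$ are positive. Replacing $y$ by $m(x)y$ with $m>0$ changes $B$ to $B+Am'/m$. So we may assume that both functions are positive on $[-1,1]\times\{0\}$. They are then positive on $L=[-1-2r,1+2r]\times\{0\}$ for some $r>0$. The form
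$$\hat\beta:=A\,dy-yB\,dx$$
is a positive multiple of $\beta$, and $d\hat\beta>0$ on a disc neighbourhood $\Delta$ of $L$ that is disjoint from $\Gamma\setminus\mathcal T$. We apply Lemma \ref{flatten} and take $\tau_0$ so small that $\Gamma\setminus\mathcal T$ persists, outside the box, on all levels with $|\tau|\leq\tau_0$.

Choose $b:\R\to[0,2]$ with support in $(-1-2r,1+2r)$ and $b=2$ on $[-1-r,1+r]$. Choose $\vartheta:\R\to\R$ with support in $(-1,1)$, with $\vartheta(v)=v$ near $0$, and with $\vartheta'\geq-r/2$. For small $\delta>0$ we perform \eqref{graph} with
$$g(x,y):=-\delta\,b(x)\,\vartheta(y/\delta).$$
The new characteristic foliation is directed by
$$\big(A-\kappa\,b\,\vartheta'(y/\delta)\big)\,\partial_x+\big(yB+\kappa\,\delta\,b'\,\vartheta(y/\delta)\big)\,\partial_y .$$
Consider its zeros in the strip $|y|\leq\delta$. For $1+r\leq|x|\leq1+2r$ the first component is at most $-r+O(\delta)$, so there are none. For $|x|\leq1+r$ the second component is $yB$, so the zeros are given by $y=0$ and $1-x^2=2\kappa$. Hence the strip contains at most two zeros, both positive, and it contains none when $\kappa=1$.

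We claim that all new levels are convex if $\delta$ is small.
\begin{itemize}
\item Let $|\tau|\leq\tau_0/3$. Then the only positive zeros are those in $\Gamma\setminus\mathcal T$. Their stable separatrices are unchanged and come from sources.
\item Let $\tau_0/3\leq|\tau|\leq\tau_0$. Before the modification these levels form a compact family of Morse--Smale spheres. The unstable separatrices of their negative saddles end at sinks. Their closures miss $L$, because $L$ consists of $e$, $p$, leaves from $e$ and a leaf into $p$. So for small $\delta$ they miss the strip, and they are unchanged.
\end{itemize}
In both cases there is no retrograde leaf, and \ref{cs1} proves the claim.

Finally, fix $k\geq1$ with $\int_S|d(k\alpha)|<2a$. The same inequality holds for the nearby levels. As $\delta\to0$ the function $g$ stays bounded in $C^1$, so the modified part of each level has area $O(\delta)$. Hence \ref{h3} holds for small $\delta$.
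\end{proof}

\textbf{Coordinates adapted to the height function.}
From now on $h$ is given by Lemma \ref{convexlevels}. We assume $\min h=0$ and put $S_t:=h^{-1}(t)$. Condition \eqref{convex} is convex in $u$ and involves only the restriction of $u$ to the level. So we can glue contact Hamiltonians with a partition of unity that depends only on $h$. This gives a contact vector field $Z$ on $S^3$ with $dh(Z)>0$ away from the critical points, which equals $Z_{\rm st}$ near the minimum and $-Z_{\rm st}$ near the maximum $q$.

Every point other than $q$ flows backwards to the minimum. Hence the Darboux chart at the minimum extends to a contactomorphism
$$(\R\times\C,\ker\alpha_{\rm st})\cong(S^3\setminus\{q\},\xi)$$
that takes $Z_{\rm st}$ to $Z$. Let $\ell\subset\R^4$ be the closed ray from the origin through $q$. Then $(\R^4\setminus\ell,\lambda_0)$ is the symplectization of $S^3\setminus\{q\}$. On the symplectization $\{s\,\alpha_{\rm st}\,|\,s>0\}$ we use the coordinates
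$$x:=-\log s,\qquad y:=s\,\zeta,\qquad z:=\sqrt s\,w .$$
They identify $(\R^4\setminus\ell,\lambda_0)$ with $\R\times\R\times\C$, equipped with
$$\lambda:=dy+y\,dx+\lambda_0(z),\qquad\omega:=d\lambda=dy\wedge dx+\omega_0(z).$$
The projection to the contact manifold is $(x,y,z)\mapsto(e^xy,e^{x/2}z)$, and it takes $\partial_x$ to $Z$. The Liouville flow is
\begin{equation}\label{liouville}
(x,y,z)\mapsto(x-r,\,e^ry,\,e^{r/2}z).
\end{equation}
We denote by $X'$ the image of $X\setminus\ell$ in these coordinates.

Nothing is lost by removing the ray. Indeed, let $0<c<1$, and assume after a unitary transformation that $\ell$ is the non-negative $x_1$-axis. Let $\chi$ be supported in the interior of $X$ and equal to $1$ near $cX$. The Hamiltonian flow of $y_1\chi$ preserves $X$ and the $x_1$-axis. For a suitable time it moves the intersection of $cX$ with this axis into $\{x_1<0\}$. So $cX$ embeds onto a compact subset of $X'$. Since $c_Z(cX)=c^2c_Z(X)$, it remains to prove the following:
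\begin{equation}\label{goal}
\text{every compact set }K\subset X'\text{ embeds into }Z(a+\varepsilon)\text{ for every }\varepsilon>0 .
\end{equation}

\textbf{The shadows of the cones.}
Let $\hat h$ be the pull-back of $h$ to $\R\times\R\times\C$. For $(y,z)\neq0$ we have $\partial_x\hat h>0$, and $\hat h(\cdot,y,z)$ has image $(0,\max h)$. So for $0<t<\max h$ the cone $H_t:=\hat h^{-1}(t)$ is a graph
$$x=G_t(y,z),\qquad(y,z)\neq0 .$$
It is invariant under \eqref{liouville}. With $\nu:=|y|+|z|^2$ this implies
\begin{equation}\label{growth}
|G_t+\log\nu|\leq C,\qquad|\partial_zG_t|\leq C\nu^{-1/2},
\end{equation}
locally uniformly in $t$.

On any graph $x=G(y,z)$, the characteristics of $\omega$ are parametrized by $y$. They are the trajectories of the Hamiltonian $G(y,\cdot)$ on $\C$, with $y$ as time. By \eqref{growth}, on $H_t$ they satisfy
\begin{equation}\label{speed}
\Big|\frac{d}{dy}|z|^2\Big|\leq2C .
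\end{equation}
Hence the characteristic through a point with $y=0$ and $z\neq0$ exists for all $y\in\R$. Let $H_t^\circ\subset H_t$ be the union of these characteristics. Let
$$\pi_t:H^\circ_t\to\C\setminus\{0\}$$
send each of them to its $z$-coordinate at $y=0$.

\begin{lem}\label{shadow}
There is a positive continuous function $m_t(\theta)$ on $(0,\max h)\times\R/2\pi\mathbb Z$ such that
$$\pi_t(H_t^\circ\cap X')\subset\big\{\,z\;\big|\;\tfrac12|z|^2\leq m_t(\arg z)\big\}\qquad\text{and}\qquad\int_0^{2\pi}m_t(\theta)\,d\theta<a .$$
\end{lem}

\begin{proof}
On $H^\circ_t$ we have $\pi_t^*\omega_0=\omega$. The map $\pi_t$ intertwines the Liouville flows, and therefore $\pi_t^*\lambda_0=\lambda$. Let $c(\theta,y)$ be the point at time $y$ on the characteristic $\pi_t^{-1}(\sqrt2e^{i\theta})$. Then $c^*\lambda=d\theta$. As a point of the symplectization we can write
$$c(\theta,y)=\varrho(\theta,y)^{-1}\,\alpha_{p(\theta,y)},\qquad p(\theta,y)\in S_t,\quad\varrho(\theta,y)>0 .$$
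The surface parametrized by $c$ meets each Liouville orbit at most once, and transversally. So $p$ is a diffeomorphism onto an open subset of $S_t$, and
$$p^*\alpha=\varrho\,d\theta .$$
Since $y=\lambda(\partial_x)=\varrho^{-1}\alpha(Z)$, we have
\begin{equation}\label{decay}
\varrho(\theta,y)\leq\frac{\max|\alpha(Z)|}{|y|}.
\end{equation}
Hence $m_t(\theta):=\max_y\varrho(\theta,y)$ is well defined and continuous in $(t,\theta)$.

Every point of $H_t^\circ$ is a multiple $r\cdot c(\theta,y)$ with $r>0$. Its image $z$ under $\pi_t$ satisfies $\frac12|z|^2=r$ and $\arg z=\theta$. The point lies in $X'$ exactly when $r\leq\varrho(\theta,y)$. This gives the inclusion.

Now let $k\geq1$. By \eqref{decay}, the function $(k\circ p)\,\varrho$ tends to $0$ as $y\to\pm\infty$, and for fixed $\theta$ its maximum is at least $m_t(\theta)$. Therefore
$$2\int_0^{2\pi}m_t\,d\theta\leq\iint\big|\partial_y\big((k\circ p)\,\varrho\big)\big|\,dy\,d\theta\leq\int_{S_t}|d(k\alpha)| .$$
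The bound on the integral now follows from \ref{h3}.
\end{proof}

\textbf{The embedding.}
We fix $K$ and $\varepsilon$ as in \eqref{goal}. The cones do not meet the axis $\{y=0,\,z=0\}$, so we modify them near it.

Choose $t_1\in(0,\varepsilon/2\pi)$ so small that $\{h\leq t_1\}$ lies in the part of the Darboux chart at the minimum where \ref{h1} holds and $Z=Z_{\rm st}$. Choose $t_2\in(t_1,\max h)$ with $\hat h<t_2$ on $K$. We take three auxiliary functions.
\begin{itemize}
\item $\chi:[0,\infty)\to[0,1]$ equals $1$ near $0$ and vanishes on $[t_1/2,\infty)$.
\item $b:\R\to(0,t_1/2)$ satisfies $b'>0$, $b(-\infty)=0$ and $\sup b\cdot\sup|\chi'|<1$.
\item $c:\R\to[0,\infty)$ is non-decreasing and unbounded, and it vanishes for $x\leq x_0$. Here $x_0$ is a large number with $K\subset\{x<x_0\}$.
\end{itemize}
We put
$$f:=\hat h+\chi(\hat h)\,b(x)+c(x).$$
Then $\partial_xf>0$ everywhere, and $f(\cdot,y,z)$ has image $(0,\infty)$ for all $(y,z)$. So each level $f^{-1}(t)$ with $t>0$ is a smooth graph over the whole $(y,z)$-space. Moreover $f(K)\subset(0,t_2)$. We study the characteristics of these levels in two ranges.

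\begin{itemize}
\item Let $0<t\leq t_1$. The level lies in $\{\hat h\leq t_1\}$, where $\hat h=e^{2x}y^2+e^x|z|^2$. So it is invariant under rotations of $z$, and $|z|$ is constant along its characteristics. In this region $\alpha=\alpha_{\rm st}$. Hence the points of $X'$ satisfy $x\geq0$ and $|z|^2\leq t_1$.
\item Let $t_1\leq t\leq t_2$. The level agrees with $H_t$ in $\{x\leq x_0\}$. By \eqref{growth} the two graphs agree outside $U:=\{\nu\leq\delta\}$, where $\delta:=e^{C-x_0}$. So \eqref{speed} holds outside $U$. In particular, a characteristic that meets $U$ satisfies $|z|^2\leq(1+2C)\delta$ at time $y=0$. We take $x_0$ so large that this number is at most $t_1$. A characteristic that misses $U$ is a characteristic of $H_t^\circ$.
\end{itemize}
In both ranges the characteristics exist for all $y$. So there is a smooth map
$$\Pi:\{0<f<t_2\}\to\C$$
that sends a point to the $z$-coordinate at time $y=0$ of its characteristic. On each level we have $\Pi^*\omega_0=\omega$. Put $\bar m_t:=m_{\max(t,t_1)}+t_1/2$. By Lemma \ref{shadow} and the two cases above,
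$$\Pi\big(K\cap f^{-1}(t)\big)\subset\big\{\tfrac12|z|^2\leq\bar m_t(\arg z)\big\}.$$
The set on the right has area less than $a+\pi t_1<a+\varepsilon/2$. We enlarge $\bar m$ slightly to a function that is smooth in $(t,\theta)$. This gives a smooth family of star-shaped discs of area less than $a+\varepsilon$. By Moser's argument there is a smooth family $\psi_t$ of area preserving diffeomorphisms of $\C$ that maps these discs into $D(a+\varepsilon)$. Put $W:=\psi_f\circ\Pi$.

The closed form $\omega-W^*\omega_0$ vanishes on each level of $f$, and these levels are copies of $\R^3$. Therefore
$$\omega=dP\wedge df+W^*\omega_0$$
for some smooth function $P$. In other words, the map
$$\Psi:=(P,f,W):\{0<f<t_2\}\to\R^2\times\C$$
is symplectic, and in particular it is an immersion. The fibres of $(f,W)$ are single characteristics, and $P$ is strictly monotone along each of them because $\Psi$ is an immersion. Hence $\Psi$ is injective. By construction $\Psi(K)\subset Z(a+\varepsilon)$. This proves \eqref{goal} and completes the proof of Proposition \ref{keyprop}.\qed

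\section{Bounds on the trunkenness}

In this section we prove Proposition \ref{bounds}.

\textbf{The bound by the crossing number.}
We fix coordinates as in \eqref{crdef} and denote by $c$ the value of the expression under the infimum. Since $d\alpha$ is smooth on $S^3$,
\begin{equation}\label{Bdecay}
|B(p)|\leq C\,(1+|p|^2)^{-2}.
\end{equation}
For a unit vector $e$ put
$$c(e):=\int_{e^\perp}\int_\R\int_\R\big|\langle B(w+ze)\times B(w+z'e),\,e\rangle\big|\,dz\,dz'\,dw .$$
Writing $q-p$ in polar coordinates, we see that the mean of $c(e)$ over the unit sphere is $2c$. We fix $e$ with $c(e)\leq2c$ and use the coordinates $(w,z)\in\R^2\times\R$. In them
$$d\alpha=b\,dw_1\wedge dw_2+dz\wedge\eta_z ,$$
where $\eta_z$ is a family of $1$-forms on $\R^2$. We define a seminorm on $\R^2$ by
$$F(v):=\int_\R|\eta_z(v)|\,dz .$$
The $F$-length of a curve is the flux through the vertical wall over it. By \eqref{Bdecay}, $F$ extends continuously by zero to $S^2=\R^2\cup\{\infty\}$.

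At each point, $F$ is the support function of the Minkowski integral of the segments $[-\eta_z,\eta_z]$. This convex body has area $2\iint|\eta_z\wedge\eta_{z'}|\,dz\,dz'$, and the integral of this area over $\R^2$ is $2c(e)$. The smallest ellipse around a symmetric convex body in the plane has at most $\pi/2$ times its area. The area density of a Riemannian metric is $1/\pi$ times the area of its dual unit disc. We apply these two facts to the sum of $F$ and a small multiple of the round norm, and we smooth the result. For every $\varepsilon>0$ this gives a Riemannian metric $g$ on $S^2$ with
$$F\leq|\cdot|_g,\qquad\area(g)\leq c(e)+\varepsilon\leq2c+\varepsilon .$$
By the main theorem of \cite{Lio}, every Riemannian two-sphere carries a Morse function $f$ whose levels have length at most $52\sqrt{\area(g)}$. We fix such a function.

For $k>0$ and $t\in\R$ let $\Sigma_{k,t}\subset\R^3$ be the graph $z=kf(w)+t$. We claim that
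\begin{equation}\label{steep}
\limsup_{k\to\infty}\,\sup_t\,\Fl(\Sigma_{k,t})\leq52\sqrt{2c+\varepsilon}.
\end{equation}
Put $\Lambda(z,s):=\int_{f^{-1}(s)}|\eta_z|$. The coarea formula gives
$$\Fl(\Sigma_{k,t})\leq\int_{\R^2}|b(w,kf(w)+t)|\,dw+\int_\R\Lambda\Big(z,\frac{z-t}{k}\Big)\,dz .$$
The levels of $f$ have measure zero. So by \eqref{Bdecay} the first term tends to $0$ as $k\to\infty$, uniformly in $t$. Since $f$ is Morse, $\Lambda(z,\cdot)$ is continuous with compact support, and by \eqref{Bdecay} it is bounded by $C(1+z^2)^{-1}$. By dominated convergence, the second term differs from $\int\Lambda(z,-t/k)\,dz$ by an amount that tends to $0$ uniformly in $t$. This last integral is the $F$-length of a level of $f$, so \eqref{steep} follows.

It remains to close up the graphs to spheres. Fix $k$ and a cut-off function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For large $R$, the map
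$$\Phi(p):=p+\chi(|p|/R)\,kf(w)\,e,\qquad p=(w,z),$$
is a compactly supported diffeomorphism of $\R^3$. Its derivative and its displacement are bounded independently of $R$. It takes the part of a horizontal plane inside $\{|p|\leq R\}$ into one of the graphs $\Sigma_{k,t}$.

Let $h_0$ be a height function on $S^3$ whose levels are the round spheres of the pencil with limit points $\pm R'e$. As $R'\to\infty$, these levels converge to horizontal planes in $C^1$ on $\{|p|\leq R\}$. The part of a round sphere outside this ball has spherical area $O(R^{-2})$, and so its image under $\Phi$ has flux $O(R^{-2})$. We test the trunkenness on the height function $h_0\circ\Phi^{-1}$, and let first $R'$ and then $R$ tend to infinity. This gives
$$\Tks(\alpha)\leq\sup_t\,\Fl(\Sigma_{k,t}).$$
Together with \eqref{steep}, this proves (i).

\textbf{The bound by a disc-like section.}
We write the points of $S^3$ as $(\cos r\,e^{i\varphi},\sin r\,e^{i\theta})$ with $r\in[0,\pi/2]$. After a diffeomorphism, the pages of the open book are the discs $\{\theta={\rm const}\}$. We write
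$$d\alpha=b_1\,dr\wedge d\varphi+b_2\,d\theta\wedge d\varphi+b_3\,dr\wedge d\theta .$$
The coefficients are smooth and $b_2=O(r)$. The pages are transverse to the flow, so $\iint|b_1|\,dr\,d\varphi=T$ for each $\theta$.

For small $\delta>0$ choose an increasing diffeomorphism $\sigma$ of $[0,1]$ that is linear near $0$ and satisfies $\sigma(\sin\delta)\geq1-\delta$. Then $h:=\sigma(\sin r)\cos\theta$ is a height function. Each of its levels is obtained by rotating two arcs in the $\varphi$-direction, and along each arc both $r$ and $\theta$ are monotone. The part of the level with $r\leq\delta$ has flux $O(\delta)$. On the remaining part of an arc, $\theta$ varies by $O(\sqrt\delta)$, so this part contributes at most $T+O(\sqrt\delta)$. Letting $\delta\to0$ we get $\Tks(\alpha)\leq2T$, which is (ii).\qed

\end{document}
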